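\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newcommand{\PP}{{\sf P}}
\newcommand{\EE}{{\sf E}}
\newcommand{\Var}{{\sf Var}\,}
\newcommand{\Cov}{{\sf Cov}}

\title{On the concentration of the chromatic number of the binomial random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $a$ be the largest integer for which the expected number of independent $a$-sets in $G(n,1/2)$ is at least one, and write this expectation as $n^{\theta}$. We study two questions about the chromatic number $\chi$ of $G(n,1/2)$.

First, how tightly is $\chi$ concentrated? We prove that $\Var\chi\leq n^{\max\{\theta,1-\theta\}+o(1)}$. This establishes, for all $n$, the upper bound in the Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith. It shortens the concentration intervals of Shamir--Spencer and Alon by a power of $n$ whenever $\theta$ is bounded away from $0$ and $1$, down to $n^{1/4+o(1)}$ at $\theta=1/2$.

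Second, is this the true exponent of the variance? We show that it is for a set of $n$ of positive lower density.
\end{abstract}

\section{Introduction}

For a family of graphs $\mathcal{F}$, consider the largest order of an induced subgraph of $G(n,p)$ that belongs to $\mathcal{F}$, where $p$ is constant. For edgeless graphs this is the independence number, which asymptotically almost surely (a.a.s.) takes one of two consecutive values~\cite{BE,Matula}. The same holds for trees~\cite{KSZ}, and for $K_r$-free graphs and $p=1/2$ a bounded number of values suffices~\cite{BMM}. Balogh and Zhukovskii~\cite{BZ} showed that wide fluctuations also occur. For graphs with $k$ vertices and $p\binom k2+o(k)$ edges they found that the concentration interval has length of order $\sqrt{n/\ln n}$.

The best known question of this kind concerns partitions into independent sets: how long is the concentration interval of the chromatic number $\chi$ of $G(n,1/2)$? It was raised by Erd\H{o}s and by Bollob\'as (see~\cite{Bol04}).\\

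In 1987, Shamir and Spencer~\cite{SS} proved that the fluctuations of $\chi$ are $O(\sqrt n)$, and Alon improved this to $O(\sqrt n/\ln n)$ (see~\cite{Scott}). Bollob\'as~\cite{Bol88} found the asymptotic value of $\chi$, and Heckel~\cite{Hec18} determined $n/\chi$ up to $o(1)$. In 2021, Heckel~\cite{Hec21} showed that $\chi$ is not concentrated on any sequence of intervals of length $n^{1/4-\varepsilon}$. Heckel and Riordan~\cite{HR} raised the exponent to $1/2-\varepsilon$. These lower bounds hold for infinitely many $n$, and they leave open whether $\chi$ is far better concentrated for other $n$.

The expected answer depends on the number of largest independent sets. Put
$$
\mu_t=\binom nt2^{-\binom t2},\qquad a=\max\{t:\mu_t\geq1\},\qquad \mu_a=n^{\theta},\qquad \lambda=\max\Big\{\frac\theta2,\frac{1-\theta}2\Big\}.
$$
As $n$ grows, $\theta$ repeatedly sweeps the interval $[0,1]$, so $\lambda$ oscillates between $1/4$ and $1/2$. The {\it Zigzag Conjecture} of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith (see~\cite{HR}) asserts that a.a.s.\ $\chi$ lies in an interval of length $n^{\lambda+o(1)}$, and that no interval of length $n^{\lambda-\varepsilon}$ contains it with probability bounded away from zero.

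Heckel and Panagiotou~\cite{HP} gave evidence for the conjecture by studying colourings with bounded class sizes. They proved two-point concentration in $G(n,m)$ when the classes have size at most $a-2$. For classes of size at most $a-1$ in $G(n,1/2)$, they located the optimum up to $O(n^{0.99})$ when $\mu_{a-1}$ is not too small. For $\chi$ itself, as far as we know, no interval of length $n^{1/2-\varepsilon}$ has been obtained along any infinite sequence of $n$.\\

Our main result is the upper bound of the conjecture. Below, $k_0=k_0(n)$ is a first moment threshold, given by the explicit convex program~(\ref{k0}).

\begin{theorem}\label{th1}
Let $\chi=\chi(G(n,1/2))$.
\begin{enumerate}
\item[(i)] We have $\Var\chi\leq n^{2\lambda+o(1)}$. Consequently, a.a.s.\ $\chi$ lies in an interval of length $n^{\lambda+o(1)}$.
\item[(ii)] We have $\EE|\chi-k_0|\leq n^{2\lambda+o(1)}$.
\end{enumerate}
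\end{theorem}

{\it Remark.} Outside a set of $n$ of upper density $O(\varepsilon)$, the interval has length at most $n^{1/2-\varepsilon}$. When $\theta\to1/2$, it has length $n^{1/4+o(1)}$. Together with~\cite{HR}, this shows that the exponent of the concentration interval does oscillate with $n$.\\

In the other direction, Theorem~\ref{th1} and the planting idea of~\cite{Hec21,HR} determine the exponent of the variance for a positive proportion of all $n$.

\begin{theorem}\label{th2}
Let $1/2\leq x_1<x_2<1$. There is a set of integers $n$ of positive lower density along which $\theta\in[x_1,x_2]$ and $\Var\chi=n^{2\lambda+o(1)}$.
\end{theorem}

We do not prove the lower bound of the Zigzag Conjecture for all $n$.\\

The main step in the proof of Theorem~\ref{th1} bounds the variance of $\chi$ by roughly the {\it logarithm} of the second moment of the number of colourings. An exponentially large second moment is therefore affordable, which keeps the counting short.

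Several ideas come from earlier work. Bounding a variance by the overlap of the optimisers of two correlated instances is Chatterjee's method~\cite{Cha}, and exponential versions appear in~\cite{Tan}. Controlling overlaps by an annealed two-replica sum is in the spirit of Guerra and Toninelli~\cite{GT}. Boosting an exponentially small second moment bound by concentration is due to Frieze~\cite{Fri}. The optimisation over class sizes follows~\cite{PS,HR,HP}, and the obstruction caused by partial colourings at small $\theta$ was identified in~\cite{HP}. The correction for exchanges of classes in Claim~\ref{c:swap} resembles the clustering of independent sets in~\cite{BH}.

\section{Preliminaries}

Throughout, $G=G(n,1/2)$ has vertex set $[n]$, and
$$
M=\frac2{\ln2}=2.885\ldots,\qquad b=a-1,\qquad s=\frac nb,\qquad \mu_t(u)=\binom ut2^{-\binom t2}.
$$
We write $(n)_v$ for the falling factorial and $z_+=\max\{z,0\}$. Vertex exposure gives $\Var\chi\leq n$~\cite{SS}.

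\subsection{Independent sets}

It is standard that $a=2\log_2n-2\log_2\log_2n+O(1)$, so $b=(M+o(1))\ln n$. The ratio $\mu_{t-1}/\mu_t=t2^{t-1}/(n-t+1)$ increases with $t$. For large $n$ it is at most $n$ when $t\leq a+1$, and it equals $n^{1+o(1)}$ when $t\sim b$. Hence $0\leq\theta\leq1$, and
\begin{equation}\label{mu}
\mu_{b-i}=n^{1+\theta+i+o(1)}\ \text{ for fixed }i,\qquad 1\leq\mu_{b-i}\leq n^{i+2}\ \text{ for }0\leq i<b.
\end{equation}
For $t\leq b$ and $u\leq n$ we have $\mu_t(u)\leq\mu_t(u/n)^t$, with asymptotic equality if $u=\Theta(n)$. We also need
\begin{equation}\label{mid}
\binom bq^2\Big/\mu_q\leq n^{-2+o(1)}\qquad(2\leq q\leq b-1).
\end{equation}
Indeed, $\binom bq\leq b^{\min\{q,b-q\}}$, and $\ln\mu_q-2\min\{q,b-q\}\ln b$ is concave on each side of $b/2$. So it suffices to check $q=2$, $q=b-1$ and $q=b/2+O(1)$, where the bound is clear.

\subsection{Partitions and profiles}

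A {\it packing} $\sigma$ is a family of $|\sigma|$ disjoint non-empty subsets of $[n]$, called {\it classes}. It is a {\it partition} if it covers $[n]$, and it is {\it proper} in a graph if all its classes are independent. The {\it overlap} $R(\sigma,\tau)$ is the number of pairs of vertices that lie both in a class of $\sigma$ and in a class of $\tau$.

If all classes have size at most $b$, the {\it profile} of the packing is $m=(m_1,\ldots,m_b)$, where $m_t$ counts the classes of size $t$. There are at most $(n+1)^b$ profiles. Put $|m|=\sum m_t$, $v(m)=\sum tm_t$ and $w_t=t!\,2^{\binom t2}$. The expected number of packings with profile $m$ that are proper in $G$ is
$$
E_m=\frac{(n)_{v(m)}}{\prod_t m_t!\,w_t^{m_t}}.
$$
For a real vector $z\geq0$, let $\Psi(z)=\ln n!-\sum_tz_t\ln(z_tw_t/e)$. If $v(m)=n$, then $\ln E_m\leq\Psi(m)\leq\ln E_m+O(b^2)$.

Classes of size $b$ are called {\it top} classes. Let $E(j)$ be the value of $E_m$ for the profile consisting of $j$ top classes only. The ratio $E(j+1)/E(j)=\mu_b(n-jb)/(j+1)$ decreases in $j$, so the $j$ with $E(j)\geq1$ form an interval $\{0,\ldots,j^*\}$. A vector $z\geq0$ is {\it admissible} if $v(z)=n$ and $z_b\leq j^*$. A partition is admissible if its classes have size at most $b$ and its profile is admissible. Define
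\begin{equation}\label{k0}
k_0=\min\{|z|:\ z\text{ is admissible and }\Psi(z)\geq0\}\leq n.
\end{equation}
Finally, let $\varphi(\beta)=\beta+(1-\beta)\ln(1-\beta)$ and $g(\beta)=M\varphi'(\beta)=-M\ln(1-\beta)$.

\begin{claim}\label{c:stirling}
Suppose that $\theta\to x$, that $m_{b-i}/s\to\eta_i$ for each $i\geq0$, and that $\sum_{i>J}(i+3)m_{b-i}=O(se^{-J})+o(s)$ uniformly in $J$. Then $v(m)/n\to|\eta|:=\sum\eta_i$, and
$$
\ln E_m=\big(T(\eta)+o(1)\big)\frac nM,\qquad\text{where }\ T(\eta)=\sum_i(x+i)\eta_i-M\varphi(|\eta|).
$$
The same formula holds for $\Psi(m)$ if $m$ is a real vector with $v(m)=n$.
\end{claim}

{\it Proof.} The tail condition gives $|m|=O(s)$ and $v(m)/n\to|\eta|$. By Stirling's formula, $\ln((n)_v/n^v)=-n\varphi(v/n)+O(\ln n)$. Also $n^t/w_t\sim\mu_t$, and $\sum\ln m_t!=|m|\ln n+O(s\ln b)$. Thus $\ln E_m=\sum m_t\ln(\mu_t/n)-n\varphi(|\eta|)+o(n)$. Now apply~(\ref{mu}) and $s\ln n\sim n/M$. The computation for $\Psi$ is identical. $\Box$

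\subsection{A covariance inequality}

For $\rho\in[0,1]$, let $G^\rho$ be obtained from $G$ by resampling each pair independently with probability $1-\rho$. The pair $(G,G^\rho)$ is exchangeable, and a given pair of vertices is a non-edge of both graphs with probability $(1+\rho)/4$. Hence
\begin{equation}\label{noise}
\PP(\sigma\text{ is proper in }G,\ \tau\text{ is proper in }G^\rho)=\Big(\frac{1+\rho}2\Big)^{R(\sigma,\tau)}\PP(\sigma,\tau\text{ are proper in }G).
\end{equation}
For a function $F$ of a graph, write $\partial_eF(G)=F(G+e)-F(G-e)$.

\begin{claim}\label{c:cov}
If $F$ and $H$ are increasing, then
$$
\Cov(F,H)\leq\int_0^1\EE\sum_{e\notin G\cup G^\rho}\partial_eF(G)\,\partial_eH(G^\rho)\,d\rho.
$$
\end{claim}

{\it Proof.} In the Fourier--Walsh expansion,
$$
\frac14\sum_e\EE\big[\partial_eF(G)\partial_eH(G^\rho)\big]=\sum_{A\neq\varnothing}|A|\rho^{|A|-1}\hat F(A)\hat H(A),
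$$
and the right side integrates to $\Cov(F,H)$. Each product $\partial_eF(G)\partial_eH(G^\rho)$ is non-negative and independent of the event $e\notin G\cup G^\rho$, which has probability at least $1/4$. $\Box$

\section{Proof of Theorem~\ref{th1}}

It suffices to prove that every sequence of $n$ has a subsequence along which the theorem holds. So assume that $\theta\to x$. If $x\in\{0,1\}$, both bounds are $n^{1+o(1)}$ and there is nothing to prove. Let $0<x<1$ and
$$
L=n^{\max\{x,1-x\}}\geq\sqrt n.
$$
All $o(1)$ terms below are uniform in the profiles, the partitions and $\rho$.

In Section~\ref{s:profile}, we solve the program~(\ref{k0}). In Section~\ref{s:overlap}, we state two counting estimates and deduce that nearly optimal colourings of $G$ and $G^\rho$ have small overlap. In Section~\ref{s:location}, we use this to bound the number of colours from above, and in Section~\ref{s:variance} we use it again to bound the variance. The counting estimates are proved in Sections~\ref{s:second} and~\ref{s:swap}.

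\subsection{The optimal profile}\label{s:profile}

Let $\beta^*\in(0,1)$ be the positive root of $x\beta=M\varphi(\beta)$. By Claim~\ref{c:stirling}, $j^*\sim\beta^*s$. Since $\varphi(\beta)=\sum_{l\geq2}\beta^l/(l(l-1))\leq\beta\varphi'(\beta)/2$, we have $g(\beta^*)\geq2x$. Therefore
\begin{equation}\label{free}
\mu_b(u)=n^{1+x-g(\beta^*)+o(1)}\leq n^{1-x+o(1)}\qquad\text{whenever }u\sim(1-\beta^*)n.
\end{equation}
In particular, $E(j+1)\leq E(j)/2$ for $j\geq j^*$. So the maximum number $\nu$ of disjoint independent $b$-sets in $G$ satisfies
\begin{equation}\label{nu}
\EE(\nu-j^*)_+\leq\sum_{j>j^*}E(j)\leq2.
\end{equation}

For $r\in[1,16]$, define an admissible vector $y$ by
$$
y_b=\min\{c,j^*\},\qquad y_{b-i}=c\,r^i\prod_{l=0}^{i-1}\Big(1-\frac lb\Big)2^{-l}\quad(1\leq i<b),
$$
where $c=\Theta(s)$ is determined by $v(y)=n$. Let $\bar\imath=\sum_ii\,y_{b-i}/|y|$. By Claim~\ref{c:stirling}, applied along subsequences, $\Psi(y)=(x+\bar\imath-M+o(1))n/M$. For $r=1$ we have $\bar\imath\leq1.5+o(1)$, and for $r=16$ we have $\bar\imath\geq4.5-o(1)$. By continuity, we can fix $r$ so that $\Psi(y)=0$. Then
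\begin{equation}\label{mean}
n/|y|=b-\bar\imath=b+x-M+o(1).
\end{equation}

Put $A=\ln(b2^{b-1}/r)$ and $B=Ab-\ln(cw_b)\sim b^2(\ln2)/2$. Then $\ln(y_tw_t)=At-B$ for $t<b$. For $t=b$ the left side is at most the right side, with equality unless $y_b=j^*$. Let
$$
D(z)=\sum_t\Phi(z_t,y_t),\qquad \Phi(z,y)=z\ln\frac zy-z+y\geq0.
$$
For every admissible $z$, we get
\begin{equation}\label{gibbs}
\Psi(z)+D(z)=-\sum_t(z_t-y_t)\ln(y_tw_t)\leq B(|z|-|y|).
\end{equation}
In particular, $k_0=|y|$.

Pass to a subsequence along which $r$ converges and $y_{b-i}/s\to\xi_i$ for all $i$. Writing $r$ also for the limit, we have $|\xi|=1$, $T(\xi)=0$, $0<\xi_0\leq\beta^*$, and $\xi_{i+1}/\xi_i\geq r2^{-i}$, with equality for $i\geq1$. We call the case $\xi_0=\beta^*$ {\it critical}.

\begin{claim}\label{c:tame}
Let $0\leq\eta_i\leq\xi_i$ for all $i$, and let $T(\eta)\leq0$. Then $\eta=0$, or $\eta=\xi$, or the case is critical and $\eta=(\beta^*,0,0,\ldots)$. In the critical case, $2x\leq g(\beta^*)<0.14$.
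\end{claim}

{\it Proof.} Let $\psi(\beta)$ be the minimum of $T(\eta)$ over such $\eta$ with $|\eta|=\beta$. It is attained only by filling the coordinates $\eta_0,\eta_1,\ldots$ in order. The function $\psi$ is continuous, $\psi(0)=\psi(1)=0$, and $\psi$ is strictly concave between consecutive points of $0,\beta_0,\beta_1,\ldots$, where $\beta_i=\xi_0+\ldots+\xi_i$.

Suppose that $\psi$ has a global minimum inside $(0,1)$. It must be at some $\beta_i$, and the left derivative gives $x+i\leq g(\beta_i)$. Since $\psi(1)\geq\psi(\beta_i)$,
$$
\sum_{l>i}(x+l)\xi_l\geq M(1-\varphi(\beta_i))=(1-\beta_i)(M+g(\beta_i))\geq(1-\beta_i)(M+x+i).
$$
So the distribution on $q=0,1,\ldots$ with weights $\xi_{i+1+q}$ has mean at least $M-1>1.88$. These weights are proportional to $\omega^q2^{-\binom q2}$, where $\omega=r2^{-i-1}$. The mean increases with $\omega$. For $\omega=2$ the weights are $1,2,2,1,\frac14,\frac1{32},\ldots$, and the mean is below $1.7$. Hence $\omega>2$.

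It follows that $1-\beta_i\geq6\xi_{i+1}$ and $\beta_i\leq\frac14(1+\frac18+\frac1{64}+\ldots)\xi_{i+1}=\frac27\xi_{i+1}$. Thus
$$
x+i\leq g(\beta_i)\leq\frac{M\beta_i}{1-\beta_i}\leq\frac M{21}<0.14,
$$
and so $i=0$. But $\psi(\beta_0)=x\xi_0-M\varphi(\xi_0)\geq0$, with equality exactly when $\xi_0=\beta^*$. Therefore $\psi\geq0$, and it has an interior zero only at $\beta^*$ in the critical case, where the last display applies. $\Box$\\

We measure the quality of an admissible profile $\pi=(k_t)$ by
$$
U(\pi)=L+(|\pi|-k_0)_++(-\ln E_\pi)_+.
$$
By~(\ref{gibbs}),
\begin{equation}\label{U}
D(\pi)+|\ln E_\pi|=O(b^2)\,U(\pi).
\end{equation}
Call $\pi$, and the partitions with this profile, {\it regular} if $D(\pi)\leq n/\ln^3n$. Since $\Phi(k,y)\geq(\sqrt k-\sqrt y)^2$, regular profiles satisfy $k_{b-i}/s\to\xi_i$ for every $i$. Since $k\leq e^2y+\Phi(k,y)$, they also satisfy
\begin{equation}\label{tail}
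\sum_{i>J}(i+3)k_{b-i}\leq O(se^{-J})+2bD(\pi)\qquad\text{uniformly in }J.
\end{equation}
A class is {\it small} if its size is less than $b-(\ln n)^{2/3}$. The sum of $y_t$ over small sizes is $o(1)$, so there are at most $D(\pi)+1$ small classes.

\subsection{The overlap of two colourings}\label{s:overlap}

In the critical case, the second moment is inflated by pairs of partitions that share almost all their top classes. We penalise such pairs. Let $I_0(j)=j$ if the case is critical and $j\leq n^{1-x/3}$, and let $I_0(j)=0$ otherwise. If $\sigma$ and $\tau$ have $k_b$ and $k_b'$ top classes, of which $\kappa$ are common, put
$$
I(\sigma,\tau)=I_0(k_b-\kappa)+I_0(k_b'-\kappa).
$$

In the critical case, for a regular $\sigma$ and a graph $H$, let $S(\sigma,H)$ be the largest $j\leq n^{1-x/3}$ with the following property: $H$ has $j$ disjoint independent $b$-sets that are not classes of $\sigma$ and together meet at most $j$ top classes of $\sigma$. If $\sigma$ is not regular or the case is not critical, put $S(\sigma,H)=0$.

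If regular partitions $\sigma,\tau$ are proper in $H,H'$ respectively, then
\begin{equation}\label{IS}
I(\sigma,\tau)\leq2S(\sigma,H')+2S(\tau,H).
\end{equation}
Indeed, suppose that $k_b\leq k_b'$. The $k_b'-\kappa$ top classes of $\tau$ that are not in $\sigma$ meet at most $k_b-\kappa$ top classes of $\sigma$. Taking all of them, or $k_b-\kappa$ of them, shows that each summand of $I(\sigma,\tau)$ is at most $S(\sigma,H')$.

The next two claims hold with some $\Lambda=\Lambda(n)=n^{o(1)}$, $\Lambda\geq1$. They are proved in Sections~\ref{s:second} and~\ref{s:swap}.

\begin{claim}\label{c:second}
For regular profiles $\pi,\pi'$, summing over partitions $\sigma,\tau$ with these profiles,
$$
\sum_{\sigma,\tau}n^{-I(\sigma,\tau)}\,\PP(\sigma,\tau\text{ are proper in }G)\leq e^{\Lambda(U(\pi)+U(\pi'))}.
$$
\end{claim}

\begin{claim}\label{c:swap}
For every admissible $\sigma$ and every $\rho\in[0,1]$,
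$$
\EE\big[e^{S(\sigma,G^\rho)}\,\big|\,\sigma\text{ is proper in }G\big]\leq e^{\Lambda L}.
$$
\end{claim}

They imply the following bound on overlaps.

\begin{claim}\label{c:overlap}
For each $\rho$, there is a function $\Xi\geq0$ of $(G,G^\rho)$ with $\ln\EE e^\Xi\leq n^{o(1)}L$ such that the following holds. If an admissible partition $\sigma$ with profile $\pi$ is proper in $G$, and an admissible partition $\tau$ is proper in $G^\rho$, then $-\ln E_\pi\leq\Xi$ and
$$
(1-\rho)R(\sigma,\tau)\leq n^{o(1)}\big(L+\Xi+(|\sigma|-k_0)_++(|\tau|-k_0)_+\big).
$$
\end{claim}

{\it Proof.} Write $\pi,\pi'$ for the profiles of $\sigma,\tau$. Summing over admissible $\sigma$ proper in $G$ and admissible $\tau$ proper in $G^\rho$, let
$$
Z_1=\sum_\sigma\frac{e^{S(\sigma,G^\rho)}}{E_\pi}+\sum_\tau\frac{e^{S(\tau,G)}}{E_{\pi'}},\qquad
Z_2=\sum_{\sigma,\tau\text{ regular}}\Big(\frac2{1+\rho}\Big)^{R(\sigma,\tau)}\frac{n^{-I(\sigma,\tau)}}{e^{\Lambda(U(\pi)+U(\pi'))}}.
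$$
By Claim~\ref{c:swap}, $\EE Z_1\leq2(n+1)^be^{\Lambda L}$. By~(\ref{noise}) and Claim~\ref{c:second}, $\EE Z_2\leq(n+1)^{2b}$. Put $\Xi=\ln(1+Z_1+Z_2)$.

A single term of $Z_1$ gives $0\leq S(\sigma,G^\rho)\leq\Xi+\ln E_\pi$. Hence $-\ln E_\pi\leq\Xi$ and $U(\pi)\leq L+\Xi+(|\sigma|-k_0)_+$. The same holds for $\tau$. If $\sigma$ is not regular, then $R(\sigma,\tau)\leq nb\leq n^{o(1)}U(\pi)$ by~(\ref{U}), and we are done; likewise for $\tau$. If both are regular, a single term of $Z_2$ gives
$$
\frac{1-\rho}2R(\sigma,\tau)\leq R(\sigma,\tau)\ln\frac2{1+\rho}\leq\Xi+I(\sigma,\tau)\ln n+\Lambda(U(\pi)+U(\pi')).
$$
We finish by applying~(\ref{IS}), the bound on $S$ above, and~(\ref{U}). $\Box$

\subsection{An upper bound on the number of colours}\label{s:location}

Let $f(G)$ be the least number of classes in an admissible partition that is proper in $G$, and let $F=(f-k_0)_+$. We show that
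\begin{equation}\label{EF}
\EE F\leq n^{o(1)}L.
\end{equation}

First, we show that $F$ is small with a probability that is not too small. Let $\pi$ have $k_t=\lfloor y_t\rfloor$ for $t\geq2$, the remaining vertices being singletons. Then $\pi$ is admissible, $|\pi|\leq k_0+b^2$, and $|\ln E_\pi|=O(b^4)$. By~(\ref{gibbs}), $\pi$ is regular, and $U(\pi)\leq2L$.

Let $Z$ count the partitions $\sigma$ with profile $\pi$ that are proper in $G$ and have $S(\sigma,G)\leq\Lambda L+1$. Claim~\ref{c:swap} with $\rho=1$ and Markov's inequality give $\EE Z\geq E_\pi/2$. By~(\ref{IS}) and Claim~\ref{c:second}, $\EE Z^2\leq n^{4\Lambda L+4}e^{4\Lambda L}$. Therefore
\begin{equation}\label{PZ}
\PP(F\leq b^2)\geq\frac{(\EE Z)^2}{\EE Z^2}\geq\exp(-n^{o(1)}L).
\end{equation}

Next, fix $\gamma\in(0,1]$. Let $\EE_\gamma$ denote expectation under the law of $(G,G^\rho)$ reweighted by $e^{-\gamma F(G^\rho)}/\EE e^{-\gamma F}$. The number $\bar F=\EE_\gamma F(G^\rho)$ does not depend on $\rho$. The relative entropy of the new law with respect to the old one is
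$$
K=-\gamma\bar F-\ln\EE e^{-\gamma F}\geq0.
$$
By~(\ref{PZ}), both $K$ and $\gamma\bar F$ are at most $n^{o(1)}L$. The entropy inequality gives $\EE_\gamma\Xi\leq K+\ln\EE e^\Xi\leq n^{o(1)}L$.

The function $F$ is increasing, while $e^{-\gamma F}$ and $\EE[e^{-\gamma F(G^\rho)}\mid G]$ are decreasing. So Harris's inequality gives $\bar F\leq\EE F$ and $\EE_\gamma F(G)\leq\EE F$. Let $\sigma$ and $\tau$ attain $f(G)$ and $f(G^\rho)$. By Claim~\ref{c:overlap},
$$
(1-\rho)\,\EE_\gamma R(\sigma,\tau)\leq n^{o(1)}(L+\EE F).
$$
Using $R\leq n^2$ for $\rho>1-n^{-2}$, we get $\int_0^1\EE_\gamma R(\sigma,\tau)\,d\rho\leq n^{o(1)}(L+\EE F)$.

Adding an edge $e$ to $G$ increases $F$ by at most $1$, since one endpoint can be made a singleton. It leaves $F$ unchanged unless $e$ lies in a class of $\sigma$. The same applies to $G^\rho$ and $\tau$. So Claim~\ref{c:cov}, applied to $F$ and $H=-e^{-\gamma F}$, yields
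$$
\EE F-\bar F=\frac{\Cov(F,H)}{\EE e^{-\gamma F}}\leq\gamma\int_0^1\EE_\gamma R(\sigma,\tau)\,d\rho.
$$
Altogether, $\EE F\leq\Lambda'L/\gamma+\gamma\Lambda'(L+\EE F)$, where $\Lambda'=n^{o(1)}\geq1$ does not depend on $\gamma$. Taking $\gamma=1/(2\Lambda')$ proves~(\ref{EF}).

\subsection{The variance}\label{s:variance}

Let $\sigma_0$ be an optimal colouring of $G$. Split every class of size at least $a$ into singletons. If more than $j^*$ top classes remain, detach one vertex from each surplus top class. The resulting partition $\sigma$ is admissible and proper.

Let $N_t$ be the number of independent $t$-sets in $G$, and put $Y=N_a+(\nu-j^*)_+$. By~(\ref{nu}), $\EE Y\leq\mu_a+2\leq n^{o(1)}L$. Every vertex and every pair in a class of size at least $a$ lies in an independent $a$-set. So we have created at most $aY$ classes and separated at most $a^2Y$ pairs. As $\chi\leq f$, we have $(|\sigma|-k_0)_+\leq F+aY$.

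Define $\tau_0$ and $\tau$ in the same way from $G^\rho$. By Claims~\ref{c:cov} and~\ref{c:overlap} and by~(\ref{EF}),
$$
\Var\chi\leq\int_0^1\EE R(\sigma_0,\tau_0)\,d\rho\leq2a^2\EE Y+\int_0^1\EE R(\sigma,\tau)\,d\rho\leq n^{o(1)}L.
$$
Together with Chebyshev's inequality, this proves (i).

For (ii), note that $(\chi-k_0)_+\leq F$. The profile $\pi$ of $\sigma$ satisfies $-\Xi\leq\ln E_\pi\leq B(|\sigma|-k_0)$, by Claim~\ref{c:overlap} and~(\ref{gibbs}). So $(k_0-\chi)_+\leq aY+\Xi$. Taking expectations proves (ii).

\subsection{Proof of Claim~\ref{c:second}}\label{s:second}

\subsubsection{Common classes}

Let $\pi=(k_t)$ be regular. A {\it subprofile} of $\pi$ is a profile $m\leq\pi$ without small classes. Put
$$
\binom\pi m=\prod_t\binom{k_t}{m_t},\qquad h(m)=2\ln\binom\pi m-\ln E_m.
$$

\begin{claim}\label{c:h}
For every subprofile $m$, we have $h(m)\leq n^{o(1)}U(\pi)$, except possibly when the case is critical and $j:=k_b-m_b\leq n^{1-2x/5}$. In that situation, $h(m)\leq n^{o(1)}U(\pi)+2j\ln n$.
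\end{claim}

{\it Proof.} Take any sequence of pairs $(\pi,m)$ with $h(m)>0$. It suffices to prove the bound along a subsequence, so assume that $m_{b-i}/s\to\eta_i$ for all $i$. Since $\ln\binom\pi m\leq|\pi|=O(s)$, we have $\ln E_m\leq o(n)$. By~(\ref{tail}) and Claim~\ref{c:stirling}, $T(\eta)\leq0$. Put $u=n-v(m)$. Claim~\ref{c:tame} leaves three cases.\\

1) $\eta=0$. Here $u\sim n$, so $\mu_t(u)\geq n^{1+x-o(1)}$ for all sizes $t\leq b$ that are not small. Choosing the classes one at a time gives $E_m\geq\prod_t\mu_t(u)^{m_t}/m_t!$. Hence
$$
e^{h(m)}\leq\prod_t\frac{(n^2/\mu_t(u))^{m_t}}{m_t!}\leq\exp(n^{1-x+o(1)}).
$$

2) $\eta=\xi$. If $u=0$, then $h(m)=-\ln E_\pi$. Otherwise $J=\ln(n/u)\to\infty$. Let $\bar m=\pi-m$, so that $v(\bar m)=u$. Counting proper partitions with a marked subfamily of profile $m$ gives $E_\pi\binom\pi m\leq E_m\prod_t\mu_t(u)^{\bar m_t}$. As $\binom\pi m\leq n^{|\bar m|}$, (\ref{mu}) gives
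$$
h(m)\leq-\ln E_\pi+\sum_t\bar m_t\ln(n\mu_t(u))\leq-\ln E_\pi+\ln n\sum_i(i+3)\bar m_{b-i}-uJ.
$$
We have $|\bar m|\leq(1+o(1))u/b+D(\pi)+1$ and $se^{-J}=u/b$. Splitting the last sum at $i=J$ and using~(\ref{tail}), we see that it is at most $(1+o(1))uJ/b+O(b)(D(\pi)+1)$. Since $\ln n/b\to1/M<1$, we get $h(m)\leq-\ln E_\pi+O(b^2)(D(\pi)+1)$. Now apply~(\ref{U}).\\

3) The case is critical and $\eta=(\beta^*,0,\ldots)$. Here $u\sim(1-\beta^*)n$ and $m_b\sim k_b\sim\beta^*s$. For sizes $t<b$ that are not small, $\mu_t(u)\geq n^{2+x-g(\beta^*)-o(1)}\geq n^{1.8}$. Also, $E(k_b)\geq1$ and~(\ref{free}) give $E(m_b)\geq n^{(x-o(1))j}$. Using $E_m\geq E(m_b)\prod_{t<b}\mu_t(u)^{m_t}/m_t!$ as in the first case, we obtain
$$
h(m)\leq bn^{0.2}+2\ln\binom{k_b}j-\ln E(m_b)\leq\sqrt n+j\ln\frac{n^{2-x+o(1)}}{j^2}.
$$
The last term (read as $0$ if $j=0$) is at most $2j\ln n$, and it is negative when $j>n^{1-2x/5}$. $\Box$

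\subsubsection{Removing small intersections}

Fix $\sigma$ with profile $\pi$, and let $\tau$ be a uniformly random partition with profile $\pi'$. The sum in Claim~\ref{c:second} equals $E_\pi E_{\pi'}\,\EE[2^{R(\sigma,\tau)}n^{-I(\sigma,\tau)}]$. Let $\sigma^\circ,\tau^\circ$ be obtained by deleting the small classes, and put $R^\circ=R(\sigma^\circ,\tau^\circ)$. Then $R(\sigma,\tau)\leq R^\circ+b^2(D(\pi)+D(\pi')+2)$. By~(\ref{U}), it suffices to prove that, for each $\kappa$,
\begin{equation}\label{goal}
\EE\big[2^{R^\circ}{\bf 1}_\kappa\big]\leq n^{I_0(k_b-\kappa)+I_0(k'_b-\kappa)}\exp\big(n^{o(1)}(U(\pi)+U(\pi'))\big),
\end{equation}
where ${\bf 1}_\kappa$ indicates that there are exactly $\kappa$ common top classes.

A {\it cell} is a non-empty intersection of a class of $\sigma^\circ$ with a class of $\tau^\circ$. It is {\it large} if it has more than $b/2$ vertices. Each class contains at most one large cell, and the cells of size $b$ are the common top classes.

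Generate $\tau$ by a random bijection from $[n]$ to $n$ slots that are grouped into classes. Fix a candidate $\mathcal L$ for the family of large cells. Condition on the slots of the vertices covered by $\mathcal L$, and let $u$ be the number of remaining vertices. If the large cells are exactly $\mathcal L$, then the other cells consist of remaining vertices and have size at most $b/2$. We claim that they contribute a factor of at most $\exp(n^{1/2+o(1)})$ to the conditional expectation of $2^{R^\circ}$ on this event.

If $u\leq2eb^2\sqrt n$, they contain at most $ub$ pairs, and the bound is trivial. Otherwise, we sum over the possible families of cells with sizes in $[2,b/2]$. There are at most $ub^{q-1}$ sets of $q$ remaining vertices inside a class of $\sigma$. Since $(u)_v\geq(u/e)^v$, the probability that each of some given disjoint sets $Q$ falls inside a class of $\tau$ is at most $\prod_Qub^{|Q|-1}(e/u)^{|Q|}$. So the factor is at most
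$$
\exp\Bigg(\sum_{2\leq q\leq b/2}u^2\Big(\frac{eb^22^{q/2}}u\Big)^q\Bigg)\leq\exp(O(b^5)).
$$
Here we used $2^{q/2}\leq\sqrt n$, so that $eb^22^{q/2}\leq u/2$ and each term is at most $4e^2b^4$.

For a profile $\ell$ supported on $(b/2,b]$, let $W(\ell)$ be the number of packings with profile $\ell$ whose classes lie in distinct classes of $\sigma^\circ$. Define $W'(\ell)$ in the same way for $\tau^\circ$. The total number of packings with profile $\ell$ is $E_\ell\prod_q2^{\ell_q\binom q2}$. By symmetry, a given one lies in distinct classes of $\tau^\circ$ with probability $W'(\ell)$ divided by this number. Summing over $\mathcal L$, we get
\begin{equation}\label{WW}
\EE\big[2^{R^\circ}{\bf 1}_\kappa\big]\leq\exp(n^{1/2+o(1)})\sum_{\ell:\,\ell_b=\kappa}\frac{W(\ell)}{\sqrt{E_\ell}}\cdot\frac{W'(\ell)}{\sqrt{E_\ell}}.
\end{equation}

\subsubsection{Large intersections}

Sort the packings counted by $W(\ell)$ according to the numbers $m_{tq}$ of their $q$-sets that lie in classes of size $t$. There are at most $(n+1)^{b^2}$ such tables. The numbers $m_t=\sum_qm_{tq}$ form a subprofile $m$ of $\pi$, and $m_{bb}=\kappa$. A given table accounts for
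$$
\binom\pi m\prod_tm_t!\prod_{t,q}\frac1{m_{tq}!}\binom tq^{m_{tq}}
$$
packings. Moreover,
$$
\frac{E_m}{E_\ell}\leq\frac{\prod_q\ell_q!}{\prod_tm_t!}\prod_{t,q}\Big(\frac{n^{t-q}w_q}{w_t}\Big)^{m_{tq}}.
$$
We have $m_t!\leq m_{tt}!\,n^{m_t-m_{tt}}$ and $\ell_q!\leq m_{qq}!\,n^{\ell_q-m_{qq}}$. So the contribution of the table to $W(\ell)/\sqrt{E_\ell}$ is at most
$$
e^{h(m)/2}\prod_{q<t}\frac{(n\varepsilon_{tq})^{m_{tq}}}{m_{tq}!},\qquad\text{where }\ \varepsilon_{tq}^2=\binom tq^2\frac{n^{t-q}w_q}{w_t}\leq\big(b^2n2^{-(t+q-1)/2}\big)^{t-q}.
$$
Here $t\sim b$ and $q>b/2$. The last bracket is $n^{-1+o(1)}$ if $q=t-1$, and it is always at most $n^{-1/2+o(1)}$. Thus $n\varepsilon_{tq}\leq n^{1/2+o(1)}$ for all $q<t$. Using $z^l/l!\leq e^{ez-l}$ and $\sum_{q<b}m_{bq}=m_b-\kappa$, we obtain
$$
\ln\frac{W(\ell)}{\sqrt{E_\ell}}\leq n^{1/2+o(1)}+\max_{m:\,m_b\geq\kappa}\Big(\frac{h(m)}2-(m_b-\kappa)\Big).
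$$

By Claim~\ref{c:h}, the maximum is at most $n^{o(1)}U(\pi)+I_0(k_b-\kappa)\ln n$. Indeed, the additional term $j\ln n$ occurs only in the critical case, with $j=k_b-m_b\leq n^{1-2x/5}$. If $k_b-\kappa\leq n^{1-x/3}$, then $j\leq I_0(k_b-\kappa)$. Otherwise $m_b-\kappa\geq n^{1-x/3}-j\geq j\ln n$.

The same bound holds for $W'$. Substituting into~(\ref{WW}) and using $U\geq\sqrt n$ proves~(\ref{goal}). $\Box$

\subsection{Proof of Claim~\ref{c:swap}}\label{s:swap}

We may assume that the case is critical and $\sigma$ is regular. Then $x<0.07$, and the top classes of $\sigma$ cover $(\beta^*+o(1))n$ vertices. Condition on $\sigma$ being proper in $G$. The pairs of $G^\rho$ remain independent, and a $b$-set $Q$ is independent in $G^\rho$ with probability at most $P(Q)=2^{R(\sigma,\{Q\})-\binom b2}$. Below, $Q$ ranges over the $b$-sets that are not classes of $\sigma$.

First consider the sets $Q$ that meet some class in at least two vertices. We sum over the intersections of size $q\in[2,b-1]$. There are at most $n\binom bq$ choices for each. A random $b$-set contains given disjoint sets of sizes $q_1,q_2,\ldots$ with probability at most $\prod_l(b)_{q_l}/(n)_{q_l}$, and $2^{\binom q2}(b)_q/(n)_q=\binom bq/\mu_q$. By~(\ref{mid}), these sets $Q$ satisfy
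$$
\sum_QP(Q)\leq\mu_b\Bigg(\exp\Bigg(\sum_{q=2}^{b-1}n\binom bq^2\Big/\mu_q\Bigg)-1\Bigg)\leq n^{x+o(1)}.
$$

Now fix a family $\mathcal I$ of at most $n^{1-x/3}$ top classes, and let $d(Q)$ be the number of top classes outside $\mathcal I$ that $Q$ meets. Give weight $1/b$ to the vertices of these classes and weight $1$ to all other vertices. The total weight is $u\sim(1-\beta^*)n$. The sets $Q$ that meet every class at most once therefore contribute at most $u^b/w_b$ to $\sum_QP(Q)b^{-d(Q)}$. By~(\ref{free}) and the previous paragraph, the sum over all $Q$ satisfies
\begin{equation}\label{step}
\sum_QP(Q)b^{-d(Q)}\leq n^{1-x+o(1)}.
\end{equation}

Let $j\leq n^{1-x/3}$, and let $Q_1,\ldots,Q_j$ be disjoint sets that together meet at most $j$ top classes. Let $d_l$ be the number of top classes met by $Q_l$ and by no earlier set. Then $1\leq b^j\prod_lb^{-d_l}$. Sum over $Q_j,Q_{j-1},\ldots,Q_1$ in turn, each time applying~(\ref{step}) to the family $\mathcal I$ of top classes met by the earlier sets. Dividing by the $j!$ orderings, we get
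$$
\PP\big(S(\sigma,G^\rho)=j\,\big|\,\sigma\text{ is proper in }G\big)\leq\frac{(n^{1-x+o(1)})^j}{j!}.
$$
Multiplying by $e^j$ and summing over $j$ proves the claim. $\Box$

\section{Proof of Theorem~\ref{th2}}

Write $\chi_n=\chi(G(n,1/2))$, $e_n=\EE\chi_n$ and $\Delta_n=\sqrt{\Var\chi_n}$. Adding a vertex changes the chromatic number by at most $1$, so $|\Delta_n-\Delta_{n-1}|\leq1$.

For each large value of $a$, the integers $n$ with this value of $a$ and with $\theta\in[x_1,x_2]$ form an interval $[N,N']$. On it, $\theta=x_1+M\ln(n/N)+o(1)$. So $N'/N$ tends to a constant greater than $1$, while the left endpoints of successive intervals have bounded ratios. By Theorem~\ref{th1}.(i), it suffices to show that $\Delta_n\geq n^{\theta/2-o(1)}$ for a positive proportion of $n\in[N,N']$.

By Theorem~\ref{th1}.(ii) and~(\ref{mean}), $e_n=n/b+(M-\theta+o(1))n/b^2$ on this interval, in agreement with~\cite{Hec18}. Consequently,
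\begin{equation}\label{slope}
e_{N'}-e_N\geq(N'-N)\Big(\frac1b-\frac{x_2+o(1)}{b^2}\Big).
\end{equation}

Let $t\in\{a,b\}$, and recall that $N_t$ counts independent $t$-sets. By~(\ref{mu}),~(\ref{mid}) and $\theta\leq x_2<1$,
$$
\Var N_t\leq\mu_t^2\sum_{q=2}^t\binom tq^2\Big/\mu_q=O(\mu_t).
$$
Conditionally on a given $t$-set being independent, the expectation of $\chi_n$ is at most $e_{n-t}+1$. Hence $\Cov(\chi_n,N_t)\leq\mu_t(e_{n-t}+1-e_n)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{plant}
e_n-e_{n-t}\leq1+O(\Delta_n/\sqrt{\mu_t}).
\end{equation}

Cut $[N,N']$ into blocks of length $ab$, discarding the remainder. For $t=b$, the error term in~(\ref{plant}) is $o(1/a)$, because $\Delta_n\leq\sqrt n$ and $\mu_b\geq n^{3/2-o(1)}$. So $e_n$ increases by at most $a+o(1)$ across each block.

Put $\delta=(1-x_2)/2$. By~(\ref{slope}), the average increase across a block is at least $b+2\delta-o(1)$. Therefore the increase is at least $b+\delta$ for a proportion at least $\delta-o(1)$ of the blocks. Such a block consists of $b$ steps of length $a$, and one of them has $e_n-e_{n-a}\geq1+\delta/b$. For this $n$,~(\ref{plant}) with $t=a$ gives $\Delta_n=\Omega(\sqrt{\mu_a}/b)$. Since $\Delta_n$ varies by at most $ab$ within a block, $\Delta_n\geq n^{\theta/2-o(1)}$ throughout the block. $\Box$

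\end{document}
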